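# The homology of a semi-algebraic set can be computed in singly exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes all integral homology groups of an arbitrary semi-algebraic set, defined by $s$ polynomials of degree at most $d$ in $k$ variables, with complexity $(sd)^{k^{O(1)}}$. Basu, Pollack and Roy obtained this bound for the first Betti number, and it was later extended to any fixed number of homology groups. For all the groups, the best worst-case bound was doubly exponential. The algorithm uses only quantifier elimination, connected components and linear algebra. Its correctness proof uses Floer theory in the complexification.

## 1. Introduction

Let $\mathbf R$ be a real closed field and $\mathbf A\subset\mathbf R$ a subring. Let $S\subset\mathbf R^k$ be defined by a quantifier-free formula in $s$ polynomials over $\mathbf A$ of degree at most $d$, with $k,d\ge2$. Complexity counts arithmetic operations and comparisons in $\mathbf A$. As usual, evaluations of the input Boolean formula are not counted. *Singly exponential* means bounded by $(sd)^{k^{O(1)}}$.

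### Previous results

- Triangulation by cylindrical decomposition computes all homology groups with complexity $(sd)^{2^{O(k)}}$ [BPR1].
- Basu, Pollack and Roy [BPR2] compute $b_1(S)$ with complexity $(sd)^{k^{O(1)}}$.
- Basu [Ba] computes $b_0(S),\dots,b_\ell(S)$ with complexity $(sd)^{k^{O(\ell)}}$. With the same complexity, Basu and Karisani [BK] construct a simplicial complex $\ell$-equivalent to $S$. These bounds are singly exponential only for fixed $\ell$.
- The numerical algorithms of Bürgisser, Cucker and Lairez [BCL] and of Bürgisser, Cucker and Tonelli-Cueto [BCT] compute all the groups in singly exponential time outside a small set of ill-conditioned inputs. They give no such worst-case bound.

A singly exponential algorithm for all Betti numbers is a long-standing open problem (see [Ba, BK]). To my knowledge, the bounds above are the best previously known.

### New results

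**Theorem 1.** *A deterministic algorithm computes the ranks and torsion coefficients of all the groups $H_i(S;\mathbb Z)$ with complexity $(sd)^{k^{O(1)}}$. If $\mathbf A=\mathbb Z$, its bit complexity is $(sd)^{k^{O(1)}}$ times a polynomial in the bit size of the coefficients.*

The constant in the exponent is absolute, and no hypothesis is made on $S$.

**Corollary 2.** *(a) The torsion subgroup of $H_i(S;\mathbb Z)$ has order at most $\exp\big((sd)^{k^{O(1)}}\big)$.*

*(b) For integer inputs, all Betti numbers can be computed in polynomial space.*

The problem in (b) is FPSPACE-hard [BC], so it is FPSPACE-complete.

Theorem 1 rests on a geometric statement over $\mathbb R$. Let $m\ge2$, $n=m-1$ and $q(z)=z_1^2+\dots+z_m^2$. Call a real polynomial $F(z_1,\dots,z_m)$ of degree $e$, with leading form $F_e$, **tame** if:

1. $F$ and $\nabla F$ have no common complex zero;
2. $z$ and $\nabla F_e(z)$ are linearly independent for every $z\in\mathbb C^m\setminus\{0\}$ with $F_e(z)=0$.

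Let $F$ be tame and $Z=\{F=0\}\subset\mathbb C^m$. Let $L$ be a nonempty compact union of components of $Z\cap\mathbb R^m$. It is a closed $n$-manifold, oriented by $\nabla F$. For $x\in L$, define the complexified squared distance
$$\rho_x:Z\to\mathbb C,\qquad \rho_x(z)=q(z-x).$$
Given $\eta>0$, call $(x,\theta)\in L\times(0,\pi)$ **free** if $\rho_x$ has no critical value in $e^{i\theta}[\eta,\infty)$. Put
$$U_\theta=\{x\in L:(x,\theta)\text{ is free}\}.$$

**Theorem 3.** *There is $\eta_0>0$ with the following property. Let $0<\eta\le\eta_0$, and let $\theta_j$ be finitely many distinct angles such that the sets $U_{\theta_j}$ cover $L$. Let $N$ be the nerve of the indexed family of all connected components of all the $U_{\theta_j}$. Then the canonical map $\psi:L\to|N|$ induces a map of integral chain complexes that has a left homotopy inverse.*

Here a *canonical map* sends each $x$ into the simplex spanned by the members containing $x$. Any two such maps are linearly homotopic.

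No acyclicity of the members of the cover is asserted. This lets us avoid the recursive covering of intersections that causes the exponent $k^{O(\ell)}$ in earlier work. The nerve may have more homology than $L$, but Poincaré duality identifies the part that comes from $L$.

**Borrowed ideas.** Thimbles and their Floer theory follow Seidel [Se]. The bar complex below is the one in Abouzaid's generation criterion [Ab1]. Evaluating polygons along a side in $L$ goes back to [BaC, Ab2]. The open-mapping argument for compactness is in the style of [BiC]. Section 5 uses [GV] and the classical proof that cyclic polytopes are neighborly.

## 2. Thimbles

Give $Z$ the Kähler structure $(\omega,J_0)$ induced from $\mathbb C^m$. Write $\omega=d\lambda$, where the standard primitive $\lambda$ vanishes on $\mathbb R^m$. There is $c>0$ such that
$$\|dq|_{T_zZ}\|\ge c|z|\qquad\text{for all sufficiently large }z\in Z.\tag{1}$$
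Otherwise some limit $z_\infty$ of vectors $z/|z|$ would satisfy $F_e(z_\infty)=0$, with $dq(z_\infty)$ vanishing on $\ker dF_e(z_\infty)$. This contradicts tameness.

The form $d\rho_x-dq$ is bounded uniformly in $x\in L$. By (1), the critical points of all the $\rho_x$ therefore lie in one ball. So each $\rho_x$ has finitely many critical points, since they form a compact affine variety. It also follows that freeness is an open condition.

We now make the functions $\rho_x$ agree at infinity. Take a smooth cutoff $\chi$ equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and set
$$\pi_x=q+\chi(|z|/r)\,(\rho_x-q).$$
For $r\ge1$, the form $d\pi_x-dq$ is bounded independently of $r$ and $x$. Write
$$e^{-i\theta}\pi_x=G+iH,\qquad X=-J_0\nabla H,$$
with gradients taken on $Z$. The vector field $X$ is Hamiltonian and preserves $H$. It is complete because it has linear growth.

On $|z|\le r$ we have $X=\nabla G$. On $|z|\ge r$, both $X$ and $\nabla G$ differ by a bounded amount from $\nabla\operatorname{Re}(e^{-i\theta}q)$. By (1), we can fix $r$ so large that $L\subset\{|z|<r\}$ and
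$$dG(X)\ge1\quad\text{on }|z|\ge r,\text{ for all }x,\theta.\tag{2}$$
Thus $G$ increases strictly along nonconstant trajectories, and every zero of $X$ is a critical point of $\rho_x$ in $|z|<r$.

The point $x$ is a nondegenerate critical point of $\rho_x$, with quadratic part $q$ on $T_xZ=T_xL\otimes\mathbb C$. It is therefore a hyperbolic zero of $X$, with unstable space $e^{i\theta/2}T_xL$. Let $D_{x,\theta}$ be its unstable manifold.

**Lemma 4.** *There is $\eta_0>0$ such that, if $0<\eta\le\eta_0$ and $(x,\theta)$ is free, then $D_{x,\theta}$ is a properly embedded Lagrangian copy of $\mathbb R^n$. Moreover:*

*(a) $\pi_x$ maps $D_{x,\theta}$ properly to $e^{i\theta}[0,\infty)$, and only $x$ maps to $0$. The discs $D_{x,\theta}\cap\{G\le a\}$, $a>0$, vary smoothly with the free pair.*

*(b) If $(x,\theta')$ is also free and $\theta'\ne\theta$, then $L$, $D_{x,\theta}$ and $D_{x,\theta'}$ meet pairwise only at $x$, and transversally.*

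*(c) On $D_{x,\theta}\cap\{|z|\ge2r\}$, the function $q$ takes values in $e^{i\theta}(0,\infty)$.*

*Proof.* The unstable manifold is an injectively immersed $\mathbb R^n$. It is Lagrangian because the backward flow preserves $\omega$ and contracts its tangent vectors to zero. On it, $H=0$, and $G>0$ away from $x$.

Local unstable discs vary smoothly over the compact parameter space $L\times S^1$. Let $\eta_0>0$ be the minimum of $G$ on their boundary spheres. Every nonconstant trajectory leaving $x$ then reaches the level $G=\eta_0$.

Suppose $G$ stayed bounded on such a trajectory. Then $dG(X)\to0$ along a sequence of times tending to $+\infty$. By (2), the trajectory would accumulate at a critical point of $\rho_x$ with value in $e^{i\theta}[\eta_0,\infty)$. Freeness excludes this.

So every such trajectory crosses every positive level of $G$, transversally. The sublevel sets of $G$ in $D_{x,\theta}$ are therefore compact discs, obtained from a small disc by flowing for a bounded time. This proves properness and (a).

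For (b), $\pi_x$ maps the three Lagrangians into three distinct rays, and their tangent spaces at $x$ were computed above. Part (c) holds because $\pi_x=q$ on $|z|\ge2r$. ∎

This is the $\eta_0$ of Theorem 3. Fix $\eta\le\eta_0$. For a free pair $(x,\theta)$, we call $D_{x,\theta}$ a **thimble**. By (c), thimbles of different angles meet only in $|z|<2r$, whatever their base points.

## 3. Floer theory of the thimbles

### 3.1 The standard theory

Call a properly embedded Lagrangian $\mathbb R^n\subset Z$ *radial of angle $\theta$* if $q$ is proper on it and takes values in $e^{i\theta}(0,\infty)$ outside a compact subset. Thimbles are radial. We work with $L$ and finitely many radial Lagrangians of distinct angles.

All these Lagrangians are exact and Spin; note that $L$ is stably parallelizable. The residue volume form of $Z$ is real on $L$, so $L$ has the constant grading $0$. Copies of $\mathbb R^n$ can always be graded.

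*Data* means domain-dependent compatible almost complex structures and Hamiltonian terms, as in [Se, §§8–9]. We require them to equal $J_0$ and $0$ outside a compact subset of $Z$, called their support. The data $(J_0,0)$ are *trivial*. A *polygon* is a finite-energy solution of the resulting Cauchy–Riemann equation on a disc with boundary punctures, with adjacent sides on distinct Lagrangians.

The only special feature of our setting is noncompactness, which the next lemma handles.

**Lemma 5.** *Suppose the support of the data and all pairwise intersections of the Lagrangians lie in $\{|q|<R\}$. Suppose all but finitely many points of the circle $|w|=R$ can be joined to infinity by a path in $\{|w|\ge R\}$ avoiding the $q$-images of the Lagrangians. Then all polygons lie in a fixed compact subset of $\{|q|\le R\}$.*

*Proof.* Let $u$ be a polygon and $f=q\circ u$. For small $\epsilon$, the set $\{|f|>R-\epsilon\}$ is relatively compact in the domain, and $f$ is holomorphic on it. The function $f$ is not constant on any component of this set, since that component would be open and closed in the domain. So $f$ is an open map at interior points of this set.

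The image of $f$ meets each path in the hypothesis in a compact, relatively open subset. Hence it misses that path, and so it meets the circle in a finite set. By openness, no interior point of the domain maps to the circle. The interior is connected, so $|f|\le R$.

The boundary of $u$ now lies in a fixed compact set. The maximum principle for $|z|^2$, applied outside the support of the data, bounds all of $u$. ∎

For radial Lagrangians of distinct angles, the hypotheses hold for all large $R$. The proof also covers continuation equations and compact families of data. Exactness bounds energy and excludes disc and sphere bubbles. Thus the standard construction [Se, §§8–12] applies, with integer coefficients as in [Ab2]. It gives the following.

**(F1)** Consistent regular data can be chosen inductively, by arbitrarily small perturbations of consistent data. Counting rigid polygons defines finitely generated free graded groups $CF(\Lambda,\Lambda')$ and operations
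$$\mu^j:CF(\Lambda_{j-1},\Lambda_j)\otimes\dots\otimes CF(\Lambda_0,\Lambda_1)\to CF(\Lambda_0,\Lambda_j)$$
of degree $2-j$, for distinct $\Lambda_0,\dots,\Lambda_j$. These satisfy the $A_\infty$ relations. For a transverse pair the Hamiltonian may be taken to be zero, and the generators are then the intersection points.

**(F2)** Up to isomorphism, the cohomology groups $HF$ and the product induced by $\mu^2$ do not depend on the regular data. They are also unchanged by compactly supported Hamiltonian isotopies of the individual Lagrangians, since these can be absorbed into the data.

Grade $D_{x,\theta}$ by the value $n\theta/2\pi$ at $x$. In the conventions of [Se, §11], the intersection of the planes $e^{i\pi a}\mathbb R^n$ and $e^{i\pi b}\mathbb R^n$, in this order and graded by $na$ and $nb$, has degree $n(\lfloor b-a\rfloor+1)$. So for a thimble $D$ and trivial data,
$$CF(L,D)=\mathbb Z\alpha,\quad|\alpha|=n,\qquad CF(D,L)=\mathbb Z\beta,\quad|\beta|=0.$$

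### 3.2 Good pairs

Let $D=D_{x,\theta}$ and $D'=D_{x',\theta'}$ be thimbles with $\theta>\theta'$. Call $(D,D')$ **good** if
$$\mu^2(\beta',\cdot):CF(D,D')\to CF(D,L)$$
induces an isomorphism on cohomology. Here $\beta'$ generates $CF(D',L)$.

**Lemma 6.** *If the component of $U_\theta$ containing $x$ meets the component of $U_{\theta'}$ containing $x'$, then $(D,D')$ is good.*

*Proof.* First let $x=x'$, and use trivial data. By Lemma 4(b) and the degree formula, each of the three Floer complexes is $\mathbb Z$ in degree $0$. Every strip or triangle has all its corners at $x$. By exactness it has area zero, so it is constant.

The constant triangle has index $0$. An element of the kernel of its linearization is a decaying holomorphic map to $T_xZ$ with boundary on three linear Lagrangians. It vanishes by Stokes' theorem. So the triangle is regular and contributes $\pm1$, and the pair is good.

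We can move $x$ and $x'$ to a common point within their components. It therefore suffices to show that goodness is locally constant on $U_\theta\times U_{\theta'}$.

Put $R=4r^2+2$. Let $D_1,D_1'$ be thimbles of angles $\theta,\theta'$ with base points close to $x,x'$. Over $|q|\le R+4$, the thimble $D_1$ is the graph of a small exact form $dg$ in a Weinstein neighbourhood of a compact disc in $D$. Cut off $g$ between $|q|=R+2$ and $|q|=R+3$. The resulting radial Lagrangian $\widetilde D$ has three properties:

- it is the image of $D$ under a compactly supported Hamiltonian isotopy;
- it coincides with $D_1$ on $|q|\le R+1$;
- on $|q|\ge R$, its $q$-image lies in a narrow sector around angle $\theta$.

Construct $\widetilde D'$ in the same way, with a disjoint sector. Lemma 5 applies with this $R$ to both $(D_1,D_1',L)$ and $(\widetilde D,\widetilde D',L)$.

Choose regular data for the first triple supported in $|q|<R$. To do so, start with data supported in $|q|<R-1$, apply Lemma 5 with $R-1$, and perturb slightly near the compact set containing the polygons. With these data the two triples have the same generators, strips and triangles. By (F2), $(D_1,D_1')$ is good if and only if $(D,D')$ is. ∎

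### 3.3 The bar complex

Let $D_v=D_{x_v,\theta_v}$, $v\in V$, be finitely many thimbles with distinct angles. Order $V$ by decreasing angle. Define
$$B=\bigoplus_{p\ge0}\ \bigoplus_{v_0<\dots<v_p}CF(D_{v_p},L)\otimes CF(D_{v_{p-1}},D_{v_p})\otimes\dots\otimes CF(D_{v_0},D_{v_1})\otimes CF(L,D_{v_0}).$$
A word $\mathbf w=\beta_{v_p}\otimes a_p\otimes\dots\otimes a_1\otimes\alpha_{v_0}$ of generators has homological degree $\deg\mathbf w=p-\sum|a_j|$.

The differential $\partial$ is the sum over all ways of applying some $\mu^j$ to a block of consecutive letters other than the whole word. The sign of a term is $(-1)^{\sum(|a|-1)}$, where the sum runs over the letters to the right of the block. The $A_\infty$ relations give $\partial^2=0$.

For $W\subset V$, the words whose indices all lie in $W$ span a subcomplex $B_W$.

**Lemma 7.** *Let $W$ be nonempty, with largest element $w$. If $(D_v,D_w)$ is good for all $v\in W\setminus\{w\}$, then the inclusion of $B_{\{w\}}=\mathbb Z\,\beta_w\otimes\alpha_w$ into $B_W$ is a quasi-isomorphism.*

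*Proof.* Filter $B_W/B_{\{w\}}$ by the number of indices other than $w$. The terms of $\partial$ that preserve this number are the $\mu^1$ terms and the $\mu^2$ term that deletes $w$.

The associated graded complex is therefore a direct sum over nonempty chains $v_0<\dots<v_p$ in $W\setminus\{w\}$. Up to shift and signs, each summand is the cone of
$$\mu^2(\beta_w,\cdot):CF(D_{v_p},D_w)\to CF(D_{v_p},L),$$
tensored with the remaining free complexes. It is acyclic. The filtration is finite, so the quotient is acyclic. ∎

Next we map $B$ to the cochains of $L$. For a word $\mathbf w$, let $\mathcal M(\mathbf w)$ be the space of polygons with sides on $L,D_{v_0},\dots,D_{v_p}$, with the letters of $\mathbf w$ as inputs, and with one marked point on the $L$-side.

The marked point takes the place of the output puncture. The domains thus range over the usual associahedra, and consistent regular data are chosen as in (F1). The space $\mathcal M(\mathbf w)$ is a manifold of dimension
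$$n-\Big(n+\sum|a_j|\Big)+p=\deg\mathbf w.$$
The marked point gives an evaluation map $\mathrm{ev}:\mathcal M(\mathbf w)\to L$. For $p=0$ we use trivial data. The space then consists of the constant strip at $x_{v_0}$, which is regular.

Let $\mathcal K$ be a smooth triangulation of $L$ whose simplices are transverse to all the evaluation maps. Put $E_j=C^{n-j}(\mathcal K;\mathbb Z)$. Define $\Phi:B\to E$ by the signed counts
$$\Phi(\mathbf w)(\kappa)=\#\,\mathrm{ev}^{-1}(\kappa),\qquad\dim\kappa=n-\deg\mathbf w.$$

**Lemma 8.** *With the standard signs, $\Phi$ is a chain map. Each $\Phi(\beta_v\otimes\alpha_v)$ evaluates to $\pm1$ on $[L]$.*

*Proof.* The second assertion follows from the case $p=0$ above. The first is the $A_\infty$ relation with output in $CF(L,L)$ in the Morse–Bott model [Sh, §4], with simplices in place of Morse cells. We give the argument in this form.

If $\dim\kappa=n-\deg\mathbf w+1$, then $\mathrm{ev}^{-1}(\kappa)$ is one-dimensional. By Lemma 5, Gromov compactness and gluing, it has a compactification with two kinds of boundary point:

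- the marked point maps to a facet of $\kappa$;
- a rigid polygon splits off at a proper consecutive block of inputs.

The block cannot be the whole word. In that case the remaining component would be a disc on $L$, constant by exactness, and unstable. The two kinds of boundary point count $\Phi(\mathbf w)(\partial\kappa)$ and $\Phi(\partial\mathbf w)(\kappa)$ respectively.

For the signs, recall from [Se, §§11–12] that a space of polygons with inputs $y_1,\dots,y_j$ and output $y_0$ is oriented through
$$\det T\mathcal M\cong\det T\mathcal R\otimes o(y_0)\otimes o(y_1)^\vee\otimes\dots\otimes o(y_j)^\vee.$$
Here $\mathcal R$ is the space of domains and $o(y)$ is the orientation line of $y$. This isomorphism comes from capping off the inputs, and it is compatible with gluing.

For a marked polygon, capping off the inputs leaves a problem on the closed disc with Maslov index zero and Spin boundary condition. Its determinant line is canonically $\det T_{\mathrm{ev}}L$. So $\mathrm{ev}^{-1}(\kappa)$ obeys the same dimension and orientation formulas, with $|y_0|=\dim\kappa$ and $o(y_0)=\det T\kappa$.

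The boundary points therefore carry the signs of the $A_\infty$ relation, with the coboundary in the role of $\mu^1$ on the output. A remaining sign depending only on the degree is absorbed into $\Phi$. ∎

### 3.4 Nearby thimbles bound only small polygons

**Lemma 9.** *Fix a compact set of free pairs and numbers $\epsilon,\delta>0$. The following holds for all sufficiently small $h>0$. Let $(x_0,\theta_0),\dots,(x_p,\theta_p)$ lie in this set, with $p\le n$, $\theta_{j-1}-\theta_j\ge\delta$ and $|x_i-x_j|\le h$. Then:*

*(a) any two of the thimbles $D_{x_j,\theta_j}$ meet in exactly one point, transversally;*

*(b) for trivial data, every point on the $L$-side of a polygon with sides on $L,D_{x_0,\theta_0},\dots,D_{x_p,\theta_p}$ is at distance less than $\epsilon$ from $x_0$.*

*Proof.* For equal base points, (a) is Lemma 4(b). All intersections lie in $|z|<2r$, hence in smoothly varying compact discs. So (a) persists for small $h$, uniformly by compactness.

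As $h\to0$, all corners approach $x_0$. Consecutive corners can be joined, inside the relevant Lagrangian, by paths whose lengths tend to zero. By exactness, the area of a polygon is the integral of $\lambda$ around the resulting loop. So the area tends to zero uniformly.

Suppose the $L$-side passes through a point $y$ with $|y-x_0|\ge\epsilon$. For $h\le\epsilon/2$ we have $\pi_{x_j}(y)=|y-x_j|^2\ge\epsilon^2/4$. This number stays a definite distance from the ray of angle $\theta_j$. Hence a ball in $\mathbb C^m$ centred at $y$, of radius $\epsilon_1>0$ independent of $h$, misses all these thimbles.

The part of the polygon in this ball is a proper nonconstant holomorphic curve with boundary in $\mathbb R^m$. Schwarz reflection doubles it to a closed analytic curve in the ball that passes through the centre. By Lelong's inequality, that curve has area at least $\pi\epsilon_1^2$. This is impossible for small $h$. ∎

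## 4. Proof of Theorem 3

We use the acyclic carrier theorem in the following form. Let $Y$ be a simplicial complex and $C$ a chain complex with an augmentation $H_0(C)\to\mathbb Z$. An *acyclic carrier* is an increasing family of subcomplexes $C_\sigma$, indexed by the simplices of $Y$, such that the homology of each $C_\sigma$ is concentrated in degree $0$ and is mapped isomorphically to $\mathbb Z$ by the augmentation.

Given such a carrier, there is a chain map $C_*(Y)\to C$ that sends each $\sigma$ into $C_\sigma$ and each vertex to a cycle of augmentation $1$. Any two such maps are chain homotopic. Both statements follow by induction on dimension.

**Step 1: choosing the thimbles.** A vertex $c$ of $N$ is a component of some $U_{\theta_{j(c)}}$. There are finitely many vertices, since these sets are semi-algebraic. Choose compact path-connected sets $K_c\subset c$ so large that their interiors cover $L$, and that $K_c\cap K_{c'}\ne\emptyset$ whenever $c\cap c'\ne\emptyset$.

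Choose $\delta>0$ so that the intervals
$$I_j=[\theta_j,\theta_j+(2n+1)\delta]\subset(0,\pi)$$
are at mutual distance at least $\delta$, and every pair in $K_c\times I_{j(c)}$ is free.

Fix a smooth triangulation $\mathcal K$ of $L$. Choose $\epsilon>0$ so that every subset of $L$ of diameter at most $4\epsilon$ lies in the open star of a vertex of $\mathcal K$. Take $h\le\epsilon$ from Lemma 9, applied to the compact set $\bigcup_c K_c\times I_{j(c)}$.

Let $\mathcal T$ be the barycentric subdivision of a fine smooth triangulation of $L$. We require its simplices to have diameter at most $h$, and the closed star of each vertex $v$ to lie in some $K_{c(v)}$. Then $v\mapsto c(v)$ is a simplicial map $c:\mathcal T\to N$. It is a canonical map, so it is homotopic to $\psi$.

For a vertex $v$ of $\mathcal T$, put $x_v=v$. If $v$ is the barycentre of a $t$-simplex, choose
$$\theta_v\in\theta_{j(c(v))}+[2t\delta,(2t+1)\delta].$$
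Adjacent vertices then have angles at least $\delta$ apart.

For each vertex $c$ of $N$, add one extra index $v$ with $c(v)=c$ and $(x_v,\theta_v)\in K_c\times I_{j(c)}$. Choose all the angles to be distinct. This defines $V$ and the thimbles $D_v$. For a simplex $\sigma$ of $N$, let
$$V_\sigma=\{v\in V:c(v)\in\sigma\}.$$
This set is nonempty.

Any two indices $v<w$ in $V_\sigma$ give a good pair. Indeed, the connected sets $K_{c(v)}\subset U_{\theta_v}$ and $K_{c(w)}\subset U_{\theta_w}$ contain $x_v$ and $x_w$ respectively, and they intersect. So Lemma 6 applies.

**Step 2: choosing the data.** We identify a simplex $\tau$ of $\mathcal T$ with its vertex set when writing $B_\tau$. Let $A_\tau$ be the set of points of $L$ at distance less than $\epsilon$ from $\tau$.

First choose data for the lists of Lagrangians whose thimble indices lie in a single simplex of $\mathcal T$. This class of lists is closed under taking sublists. For pairs, use trivial data; by Lemmas 4(b) and 9(a), the only strips are constant. For the other polygons, use regular data sufficiently close to trivial.

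By Lemma 9(b) and Gromov compactness, we then have
$$\mathrm{ev}(\mathcal M(\mathbf w))\subset A_\tau\qquad\text{for every word }\mathbf w\in B_\tau.\tag{3}$$
Indeed, as the data become trivial, the marked component of any limit is a polygon as in Lemma 9 for a face of $\tau$. Now extend the data consistently to all remaining lists.

Move $\mathcal K$ by a generic diffeomorphism that displaces points by less than $\epsilon/2$. This makes it transverse to the evaluation maps and to the simplices of $\mathcal T$. The complexes $B$ and $E$ and the map $\Phi$ are now defined. Augment $E$ by evaluation on $[L]$, and augment $B$ through $\Phi$.

**Step 3: factoring through the nerve.** By Step 1 and Lemmas 7 and 8, both $\tau\mapsto B_\tau$ and $\sigma\mapsto B_{V_\sigma}$ are acyclic carriers. They give chain maps
$$\iota:C_*(\mathcal T)\to B,\qquad\nu:C_*(N)\to B.$$
Both $\iota$ and $\nu c_*$ are carried by the acyclic carrier $\tau\mapsto B_{V_{c(\tau)}}$. Hence
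$$\iota\simeq\nu c_*.\tag{4}$$

**Step 4: identifying $\Phi\iota$.** The set $A_\tau$ has diameter at most $3\epsilon$, so it lies in an open vertex star of $\mathcal K$. Let $O_\tau$ be the intersection of all open vertex stars containing it. This is the open star of a simplex, so it is homeomorphic to $\mathbb R^n$. It increases with $\tau$.

Let $E_\tau\subset E$ consist of the cochains supported on simplices whose interiors lie in $O_\tau$. This subcomplex computes $H_c^{n-*}(O_\tau;\mathbb Z)$. So $\tau\mapsto E_\tau$ is an acyclic carrier, and by (3) it carries $\Phi\iota$.

It also carries the intersection map $P:C_*(\mathcal T)\to E$, given by $P(\tau)(\kappa)=\pm\,\tau\cdot\kappa$. This map induces Poincaré duality, so it is a chain homotopy equivalence. With (4), we obtain
$$\Phi\nu\,c_*\simeq\Phi\iota\simeq P.$$
Thus $c_*$ has a left homotopy inverse. ∎

**Corollary 10.** *In Theorem 3, put $\xi=\psi_*[L]$. For every $i$,*
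$$H_i(L;\mathbb Z)\cong\operatorname{Im}\big(\,\cdot\frown\xi:H^{n-i}(N;\mathbb Z)\to H_i(N;\mathbb Z)\big).\tag{5}$$

*Proof.* We have $a\frown\xi=\psi_*(\psi^*a\frown[L])$. By Theorem 3, $\psi^*$ is surjective and $\psi_*$ is injective. Cap product with $[L]$ is an isomorphism. ∎

## 5. Reduction to a tame hypersurface

### 5.1 Algorithmic conventions

We use two known subroutines. For $s'$ polynomials of degree at most $d'$ in $k'$ variables in total, each has complexity and output size $(s'd')^{k'^{O(1)}}$.

- **(Q)** Quantifier elimination with a bounded number of quantifier blocks, including emptiness tests and listing realizable sign conditions [Re; BPR1, Chapters 13–14].
- **(C)** Computing quantifier-free descriptions of the connected components of a semi-algebraic set [HRS; BPR2, §10].

As in [BPR1, BPR2], a parameter that must be "sufficiently small" is implemented as a new positive infinitesimal. The quantities computed by (Q) and (C) are integer polynomials in the input coefficients, of singly exponential degree and bit size. So adjoining $O(k)$ infinitesimals multiplies the cost by a singly exponential factor.

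It suffices to prove correctness over $\mathbb R$, with successively small real parameters. Indeed, fix the shape of the defining formulas. By Hardt triviality, the homology groups, components and incidences that we use are constant on the pieces of a finite semi-algebraic partition of coefficient space, defined over $\mathbb Q$. Our assertions are therefore first-order sentences. By Tarski–Seidenberg, they hold over every real closed field and with successive infinitesimals. Semi-algebraic homology is invariant under real closed field extension [BPR1, Chapter 6].

### 5.2 The reduction

**Proposition 11.** *If $S\ne\emptyset$, one can compute a tame polynomial $F$ in $m=4k+7$ variables and a formula for a set $L$ as in Theorem 3, such that $H_i(L;\mathbb Z)\cong H_i(S;\mathbb Z)$ for $i\le k$. The cost and all degrees are singly exponential, and $O(k)$ infinitesimals are used.*

*Proof.* We twice use the Vietoris–Smale theorem [Sm] in the following form. A continuous semi-algebraic surjection of compact semi-algebraic sets with $k$-connected fibres induces isomorphisms on $H_i$ for $i\le k$.

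*Step 1: a compact set.* Write $S$ as a union of nonempty sign sets of its defining polynomials. In each sign set, replace $f>0$, $f<0$ and $f=0$ by $f\ge\delta$, $f\le-\delta$ and $|f|\le\epsilon$ respectively. Add the condition $|x|^2\le1/\delta$, and call the union $S_{\delta,\epsilon}$.

The main theorem of Gabrielov and Vorobjov [GV] says that, for
$$0<\epsilon_0\ll\delta_0\ll\dots\ll\epsilon_{k+1}\ll\delta_{k+1}\ll1,$$
the set $T=\bigcup_jS_{\delta_j,\epsilon_j}$ is homotopy equivalent to $S$. Write
$$T=T_1\cup\dots\cup T_M,\qquad T_j=\{x:g_{jl}(x)\ge0\text{ for all }l\}.$$
Here $M\le(sd)^{O(k)}$, and $T$ lies in the ball $|x|^2\le1/\delta_0$.

*Step 2: a basic compact set.* Put $a=k+2$. Identify $y\in\mathbb R^{2a+1}$ with a univariate polynomial $y(t)$ of degree at most $2a$. Take $\gamma>0$ so small that $|\gamma g_{jl}|\le1$ on the ball above. Define a set $T'$ of pairs $(x,y)$ by
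$$|x|^2\le1/\delta_0,\qquad|y|^2\le(M+1)^{4a},\qquad\prod_{j=1}^My(j)\le0,$$
$$y(j)\ge0,\qquad y(j)+\gamma g_{jl}(x)\ge0\qquad\text{for all }j,l.$$
At each point of $T'$ some $y(j)$ vanishes, and this forces $x\in T_j$. So the fibre over $x$ is the union of the compact convex sets $Y_j$ cut out in it by $y(j)=0$, for $j\in J(x)=\{j:x\in T_j\}$.

Let $J\subset J(x)$ with $1\le|J|\le a$. The polynomial $\prod_{j\in J}(t-j)^2$ vanishes on $J$, is at least $1$ at all other integers, and has norm at most $(M+1)^{2a}$. It therefore lies in $\bigcap_{j\in J}Y_j$.

So the nerve of the $Y_j$ contains the $(k+1)$-skeleton of the simplex on $J(x)$. By the nerve theorem, the fibre over each $x\in T$ is nonempty and $k$-connected. Hence $H_i(T')\cong H_i(T)$ for $i\le k$.

*Step 3: a closed manifold.* Write $T'=\{w:g_l(w)\ge0\text{ for all }l\}$, using the inequalities above. For small $\epsilon>0$, the bounded open set
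$$\Omega=\{w:g_l(w)+\epsilon>0\text{ for all }l\}$$
is homotopy equivalent to $T'$. This follows by triangulating the proper semi-algebraic function $\max(0,\max_l(-g_l))$ near its zero set.

The polynomial $f=\prod_l(g_l+\epsilon)$ is positive on $\Omega$ and vanishes on its boundary. Choose $\delta>0$ so small that $f<1/\delta$ on $\Omega$ and $f$ has no critical value in $(0,\delta]$. Then $\Omega$ deformation retracts onto the compact set $\Omega_\delta=\Omega\cap\{f\ge\delta\}$.

With new variables $u\in\mathbb R^{k+2}$, put
$$F_0=f(w)-\delta-|u|^2,\qquad O=\Omega\times\{|u|^2<1/\delta\},\qquad L_0=O\cap\{F_0=0\}.$$
The set $L_0$ is a compact nonsingular hypersurface, and $F_0$ has no zero on $\partial O$. The fibres of $L_0\to\Omega_\delta$ are points or spheres $S^{k+1}$. So $H_i(L_0)\cong H_i(S)$ for $i\le k$. The number of variables is $k+(2k+5)+(k+2)=m$.

*Step 4: tameness.* Let $e=\max(3,\deg F_0)$ and
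$$F_1=\sum_{j=1}^m2^{j(e-2)}z_j^e-1.$$
This polynomial clearly satisfies the first condition of tameness. Suppose it violates the second at some $z\ne0$. Then $\nabla F_1(z)$ is a nonzero multiple of $z$, and Euler's identity gives $q(z)=0$. The nonzero coordinates of $z$ satisfy $|z_j|=C2^{-j}$ for a common constant $C$. So the first nonzero term of $\sum z_j^2$ exceeds the sum of the others in modulus, a contradiction. Hence $F_1$ is tame.

Tameness in degree $e$ is a Zariski-open condition. The second condition says that a projective system has no solution. Given the second, the first says that the projective closure is nonsingular. Therefore $F=F_0+\zeta F_1$ is tame for all but finitely many $\zeta$.

For small $\zeta>0$, the set $L=O\cap\{F=0\}$ is compact and diffeomorphic to $L_0$. It is open and closed in the real zero set of $F$.

The construction uses $O(k)$ small parameters. It multiplies singly exponentially many polynomials in $O(k)$ variables, so the stated bounds hold. ∎

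## 6. The algorithm

*Proof of Theorem 1.* Test whether $S$ is empty. If it is not, compute $F$ and $L$ by Proposition 11. Since $H_i(S)=0$ for $i>k$, it remains to compute the homology of $L$. Adjoin an infinitesimal $\eta$.

**Step 1: the cover.** For real $t$, let $U(t)=U_\theta$, where $\theta=\arg(t+i)$. A point $x\in L$ lies outside $U(t)$ exactly when there are a complex vector $z$, a complex number $\ell$ and a real number $a>0$ with
$$F(z)=0,\qquad z-x=\ell\,\nabla F(z),\qquad q(z-x)=a(t+i),\qquad a^2(1+t^2)\ge\eta^2.$$
This is an existential formula in $O(k)$ real variables.

Each $\rho_x$ has finitely many critical values, so each $x$ lies outside $U(t)$ for only finitely many $t$. Hence the set
$$\{(x,t_0,\dots,t_n):x\in L\setminus(U(t_0)\cup\dots\cup U(t_n))\}$$
has dimension at most $n$. Its projection to $(t_0,\dots,t_n)$-space lies in a hypersurface defined over the current field.

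Take $t_0,\dots,t_n$ to be new successive infinitesimals. They are algebraically independent over that field, so the sets $U_j=U(t_j)$ cover $L$. Compute these sets by (Q).

**Step 2: the nerve.** Compute the components of each $U_j$ by (C). There are singly exponentially many. Components of the same $U_j$ are disjoint, so $\dim N\le n$. Compute $N$ by testing each set of at most $n+1$ components for a common point. Since $n=O(k)$, the number of tests is singly exponential.

**Step 3: the class $\xi$.** Normalize the functions $\min(1,\operatorname{dist}(x,L\setminus U_j))$ to have sum $1$, and call the results $\phi_0,\dots,\phi_n$. Let $c_j(x)$ be the component of $U_j$ containing $x$. Then
$$\psi(x)=\sum_{j:\,x\in U_j}\phi_j(x)\,c_j(x)$$
is a canonical map.

Put $\phi=(\phi_1,\dots,\phi_n)$. Let $L^+$ and $L^-$ be the sets of points of $L$ where $\phi$ is differentiable with positive and negative Jacobian respectively. The graph of $\phi$ and the sets $L^\pm$ are defined with a bounded number of quantifier blocks and $O(k^2)$ variables. For $L^\pm$, quantify over an $n\times m$ matrix, state that it restricts to the derivative of $\phi$ on $L$, and test the sign of its determinant after adding $\nabla F(x)$ as the first row. So (Q) computes these sets.

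The map $\phi$ is $C^1$ outside a semi-algebraic set of dimension less than $n$. By the semi-algebraic Sard theorem, $\phi(L\setminus(L^+\cup L^-))$ also has dimension less than $n$. A vector $b=(b_1,\dots,b_n)$ of new positive infinitesimals avoids this set and lies in the open standard simplex.

The fibre $\phi^{-1}(b)$ is therefore finite and contained in every $U_j$. We have
$$\xi=\sum_{x\in\phi^{-1}(b)}\pm\,[c_0(x),\dots,c_n(x)],$$
with sign $\pm$ for $x\in L^\pm$. Indeed, $\dim N\le n$, so the coefficient of an $n$-simplex in $\psi_*[L]$ is the degree of $\psi$ over any interior point of that simplex. We use the point with barycentric coordinates $(1-\sum b_j,b_1,\dots,b_n)$.

Each coefficient is thus the difference of the cardinalities of two explicitly described finite sets. Subroutine (C) computes these cardinalities.

**Step 4: linear algebra.** Compute a basis of the integral $(n-i)$-cocycles of $N$. Cap each basis element with $\xi$, using the Alexander–Whitney formula. By (5), the resulting cycles generate a subgroup of $H_i(N;\mathbb Z)$ isomorphic to $H_i(L;\mathbb Z)$. Hermite and Smith normal forms give its rank and torsion coefficients in bit complexity polynomial in the size of $N$ [KB].

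**Complexity.** The number of successive rounds of calls to (Q) and (C) is bounded by an absolute constant. Each round makes singly exponentially many calls. Each call has $O(k^2)$ variables, and singly exponential degree and formula length. Only $O(k)$ infinitesimals occur.

The total complexity is therefore $(sd)^{k^{O(1)}}$. For integer inputs, each round multiplies bit sizes by at most a singly exponential factor, which gives the bit bound. ∎

*Proof of Corollary 2.* (a) For $i\le k$, the group $H_i(S;\mathbb Z)$ is a direct summand of $H_i(N;\mathbb Z)$. The order of the torsion of the latter divides every nonzero minor of maximal size of the boundary matrix $\partial_{i+1}$. By Hadamard's inequality, such a minor has absolute value at most $(i+2)^{\#N/2}$, where $\#N$ is the number of simplices.

(b) Subroutines (Q) and (C) have versions that run in parallel time $(k'\log(s'd'))^{O(1)}$ [Re, HRS]. Arithmetic on integer polynomials of singly exponential size in $O(k)$ infinitesimals also takes parallel time polynomial in the input length. The same is true of the products in Proposition 11. The calls within each round are independent.

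Over $\mathbb Q$, Step 4 reduces to rank computations, which take parallel time polylogarithmic in the matrix size [Mu]. So the Betti numbers are computed by uniform circuits of polynomial depth, and hence in polynomial space. ∎

The theorem determines the homology of $S$. It does not produce a triangulation of $S$ of singly exponential size.

## References

- **[Ab1]** M. Abouzaid, A geometric criterion for generating the Fukaya category, *Publ. Math. IHÉS* 112 (2010).
- **[Ab2]** M. Abouzaid, On the wrapped Fukaya category and based loops, *J. Symplectic Geom.* 10 (2012); arXiv:0907.5606.
- **[Ba]** S. Basu, Computing the first few Betti numbers of semi-algebraic sets in single exponential time, *J. Symbolic Comput.* 41 (2006).
- **[BaC]** J.-F. Barraud, O. Cornea, Lagrangian intersections and the Serre spectral sequence, *Ann. of Math.* 166 (2007).
- **[BC]** P. Bürgisser, F. Cucker, Counting complexity classes for numeric computations II, *J. Complexity* 22 (2006).
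- **[BCL]** P. Bürgisser, F. Cucker, P. Lairez, Computing the homology of basic semialgebraic sets in weak exponential time, *J. ACM* 66 (2018).
- **[BCT]** P. Bürgisser, F. Cucker, J. Tonelli-Cueto, Computing the homology of semialgebraic sets II: General formulas, arXiv:1903.10710.
- **[BiC]** P. Biran, O. Cornea, Lagrangian cobordism I, *J. Amer. Math. Soc.* 26 (2013).
- **[BK]** S. Basu, N. Karisani, Efficient simplicial replacement of semi-algebraic sets, arXiv:2009.13365.
- **[BPR1]** S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.
- **[BPR2]** S. Basu, R. Pollack, M.-F. Roy, Computing the first Betti number and describing the connected components of semi-algebraic sets, arXiv:math/0603248.
- **[GV]** A. Gabrielov, N. Vorobjov, Approximation of definable sets by compact families, and upper bounds on homotopy and homology, *J. London Math. Soc.* 80 (2009); arXiv:0710.3028.
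- **[HRS]** J. Heintz, M.-F. Roy, P. Solernó, Description of the connected components of a semialgebraic set in single exponential time, *Discrete Comput. Geom.* 11 (1994).
- **[KB]** R. Kannan, A. Bachem, Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix, *SIAM J. Comput.* 8 (1979).
- **[Mu]** K. Mulmuley, A fast parallel algorithm to compute the rank of a matrix over an arbitrary field, *Combinatorica* 7 (1987).
- **[Re]** J. Renegar, On the computational complexity and geometry of the first-order theory of the reals I–III, *J. Symbolic Comput.* 13 (1992).
- **[Se]** P. Seidel, *Fukaya Categories and Picard–Lefschetz Theory*, European Mathematical Society, 2008.
- **[Sh]** N. Sheridan, On the homological mirror symmetry conjecture for pairs of pants, *J. Differential Geom.* 89 (2011); arXiv:1012.3238.
- **[Sm]** S. Smale, A Vietoris mapping theorem for homotopy, *Proc. Amer. Math. Soc.* 8 (1957).
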